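# Optimal inapproximability of maximum stable matching with ties and partial orders

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how well a largest weakly stable matching can be approximated. For every L ≥ 2, it is Unique-Games-hard to beat the factor (3L−2)/(2L−1) when ties have length at most L. It is Unique-Games-hard to beat 1+(1−1/L)^L when, in addition, one side has strict lists. Both bounds match known algorithms, and both hold on instances that have a perfect stable matching. With unrestricted tie length, the thresholds are 3/2 and 1+1/e. The recently announced Unique Games Theorem turns these into NP-hardness results. Without using unique games, we also show that the trivial factor 2 is optimal as soon as one side has partial orders.

## 1. Introduction

An *instance* is a bipartite graph on men and women in which every agent has a preference relation on its neighbours. Every neighbour is preferred to being unmatched. An edge outside a matching *blocks* it if both ends strictly prefer each other to their current situation. A matching is *(weakly) stable* if no edge blocks it.

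Cseh and Juhos [CJ] classified the existence problem along a hierarchy of preferences: strict lists, lists with ties, partial orders, acyclic relations, and relations with cycles. A stable matching always exists for acyclic preferences and can be found efficiently. Existence is NP-complete once one side may have cycles.

On the tractable side of this boundary, stable matchings can differ in size, and the main question is how large a one can be found. Stable matchings are maximal, so any of them is a 2-approximation. With strict lists they all have the same size [GSo]. With ties the problem is called MAX-SMTI and is NP-hard [IMMM, MIIMM].

### Previous results

The table lists the best known algorithms and the best previous lower bounds under Khot's Unique Games Conjecture (UGC) [Kh]. Lower bounds are up to an arbitrary ε > 0.

| Preferences | Algorithm | Previous bound under UGC | This paper |
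|---|---|---|---|
| ties on one side, length ≤ L | 1+(1−1/L)^L [LP2] | 5/4 [HIMY] | **1+(1−1/L)^L** |
| ties on one side | 1+1/e [LP1] | 5/4 [HIMY] | **1+1/e** |
| ties on both sides, length ≤ L | (3L−2)/(2L−1) [KPT] | 4/3 [Ya] | **(3L−2)/(2L−1)** |
| ties on both sides | 3/2 [McD] | 4/3 [Ya] | **3/2** |

So only the cases L = 2 were tight under the UGC. The four algorithmic ratios match integrality gaps of the natural linear program, due to Iwama, Miyazaki and Yanagisawa [IMY].

For the last row, Dudycz, Manurangsi and Marcinkowski [DMM] proved a 3/2 lower bound under either the Small Set Expansion Hypothesis or a strong variant of the UGC with an expansion requirement. Neither hypothesis is known to follow from the UGC.

For instances in which both sides may have partial orders, Csáji, Király and Yokoi [CKY] proved a lower bound of 2 under the UGC.

### New results

A *unique game* 𝒰 consists of a bipartite multigraph (V, V′, E) without isolated vertices, an alphabet [R], and a permutation π_e of [R] for each edge. A labelling λ satisfies the edge e = vv′, where v ∈ V, if π_e(λ(v)) = λ(v′). The value val(𝒰) is the largest fraction of edges that one labelling satisfies.

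A promise problem is *UG-hard* if there are ζ, δ > 0 such that, for every fixed R, distinguishing val(𝒰) ≥ 1−ζ from val(𝒰) ≤ δ reduces to it in deterministic polynomial time.

**Theorem 1.** Fix L ≥ 2 and ε > 0. Consider either of the following classes of instances, with the indicated constant p.

- (a) All ties have length at most L, and p = (L−1)/(2L−1).
- (b) Men have strict lists, women have ties of length at most L, and p = (1−1/L)^L.

For instances in the class with n men and n women, it is UG-hard to distinguish between these cases:

- some stable matching has size n;
- every stable matching has size at most (1/(1+p)+ε)n.

This holds even if every list has at most one tie, placed at its head.

**Theorem 2.** For every ε > 0, it is NP-hard to approximate the maximum size of a stable matching within 2−ε when women have partial orders. This holds even if those orders have no three-element chain and the men's lists are restrictions of one common strict order.

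The proof of Theorem 2 uses only the classical hardness of Label Cover.

The UGC states that for all ζ, δ ∈ (0,1/2), the gap problem for unique games is NP-hard for some R. A September 2026 preprint of OpenAI [OAI, Theorem 1.1] proves this statement, for unweighted simple bipartite games. We use that result only to replace "UG-hard" by "NP-hard" in the following corollary. Without it, the entries of the corollary that come from Theorem 1 hold under the UGC.

**Corollary 3.** Unless P = NP, the best approximation ratios achievable in polynomial time are exactly the following.

| men \ women | strict | ties | partial order or acyclic |
|---|---|---|---|
| strict | 1 | 1+1/e | 2 |
| ties | 1+1/e | 3/2 | 2 |
| partial order or acyclic | 2 | 2 | 2 |

For ties of length at most L, replace 1+1/e by 1+(1−1/L)^L and 3/2 by (3L−2)/(2L−1).

The upper bounds are those cited above. The lower bounds are Theorems 1 and 2, with L → ∞ for unrestricted ties.

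### The idea

Maximizing the size of a stable matching can simulate maximizing the number of *unmatched* agents in a core instance. The unmatched agents form an independent set, which suggests adapting the vertex cover reduction of Khot and Regev [KR].

The obstacle is bipartiteness. A unique games test can show that unmatched men and unmatched women do not lie close to each other in the constraint graph. But one region may have spare men while a distant region has spare women. An expansion hypothesis, as in [DMM], rules this out.

We use preferences in place of expansion. We add edges at K widely separated length scales, and every agent prefers shorter scales. We then show that any imbalance between regions must be carried by the matching edges of *each scale separately*. Some scale contains at most a 1/K fraction of the matching, so the imbalance is small. The added edges create no ties, which is why the reduction is tight for every L.

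## 2. An amplification theorem, and the proof of Theorem 1

In an instance with N men and N women, the *deficiency* of a matching M is def(M) = N − |M|.

A *gadget* is an instance with ties, with equally many men and women, together with a finite indexed family (M_ω), ω ∈ Ω, of its stable matchings. For an agent a, let p_a be the probability that a is unmatched in M_ω for uniform ω. Define

- α as the maximum of p_m over men m;
- β as the maximum of p_w over women w;
- p as the average of p_m over men m.

The gadget is *admissible* if p > 0 and α+β < 1. Note that p > 0 implies α, β > 0.

**Theorem 4.** Fix an admissible gadget and ε ∈ (0,1). There are ζ, δ > 0 with the following property. For every fixed R, a deterministic polynomial-time algorithm maps a unique game 𝒰 over [R] to an instance I with N men and N women such that pN is an integer and:

1. Every preference list in I is a copy of the list of a gadget agent of the same side, followed by a strictly ordered list.
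2. If val(𝒰) ≥ 1−ζ, some stable matching M of I has (p−ε)N ≤ def(M) ≤ pN.
3. If val(𝒰) ≤ δ, every stable matching M of I has def(M) ≤ εN.

We prove this in Sections 3 and 4. First we deduce Theorem 1, using two gadgets that attain the integrality gap values of [IMY].

**The two-sided gadget.** Let Ω = [2L−1]. There is one man and one woman for each (L−1)-subset of Ω. A man and a woman are adjacent if their sets are disjoint. Every agent has L neighbours and ties them all.

The matching M_ω pairs each man A with ω ∉ A to the woman Ω∖(A∪{ω}). The unmatched agents are those whose sets contain ω, and no two of them are adjacent. Matched agents never strictly prefer another partner, so M_ω is stable. We have α = β = p = (L−1)/(2L−1) < 1/2, so the gadget is admissible.

**The one-sided gadget.** The men are the points of [L]^L. The women are the axis-parallel lines, of which there are also L^L. Adjacency is incidence. A man ranks his L lines strictly by direction, with direction 1 first. A woman ties her L points.

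Let Ω = [L]^L. In M_ω, a man u is matched to his line in the first direction j with u_j = ω_j. He is unmatched if there is no such j. A line in direction j has exactly one point with u_j = ω_j, so this is a matching.

A line in direction j is unmatched exactly when one of its fixed coordinates i < j equals ω_i. In that case all its points are matched in earlier directions, so it is in no blocking edge. Matched women never strictly prefer another partner. Hence M_ω is stable. Moreover,

$$\alpha=p=(1-1/L)^L,\qquad \beta=1-(1-1/L)^{L-1},$$

so α+β < 1 and the gadget is admissible.

**Proof of Theorem 1.** We may assume ε < p. Apply Theorem 4 to the appropriate gadget. We extend I by last-resort partners, as in the reductions from minimum maximal matching in [MIIMM].

Add men m\*_i and women w\*_i for 1 ≤ i ≤ pN, with the following lists.

- Every old agent appends all new agents of the other side to its list, in index order.
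- The new women rank all old men in one fixed strict order. The new men rank all old women in one fixed strict order.
- For the ⌊εN⌋ largest indices i, the agents m\*_i and w\*_i also accept each other, as last choice.

The extended instance has n = (1+p)N agents on each side and belongs to the required class.

Suppose val(𝒰) ≥ 1−ζ. Take M from part 2 of Theorem 4 and let k = def(M). For i ≤ k, match the i-th unmatched man, in the fixed order, to w\*_i, and match the i-th unmatched woman to m\*_i. For i > k, match m\*_i to w\*_i. These last edges exist because pN−k ≤ ⌊εN⌋. The result is a perfect matching, and we check that it is stable.

- An old edge that blocked it would also block M.
- An agent matched by M prefers its partner to every new agent.
- The i-th unmatched man prefers w\*_j to his partner only if j < i, and then w\*_j prefers her own partner. The same holds for women.
- If an edge m\*_i w\*_i is unused, both its ends have better partners.

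Now suppose val(𝒰) ≤ δ, and let M′ be stable in the extended instance. Old agents prefer all old neighbours to all new ones. So the old edges of M′ form a stable matching of I, whose deficiency k is at most εN. Thus

$$|M'|\le (N-k)+2k+\varepsilon N\le(1+2\varepsilon)N\le\Big(\frac1{1+p}+2\varepsilon\Big)n .$$

Rescaling ε completes the proof. ∎

## 3. Two lemmas

### Short lists for cross-intersecting families

Let μ_r be the distribution on subsets of [R] that includes each element independently with probability r. A family 𝒜 of subsets is *increasing* if it is closed under taking supersets.

An element i is *pivotal* for 𝒜 at S if exactly one of S∪{i} and S∖{i} lies in 𝒜. Let Inf_i^r(𝒜) be the probability of this event for S ∼ μ_r, and let I_r(𝒜) = Σ_i Inf_i^r(𝒜). We use two standard results.

- **Margulis–Russo formula** [OD, §8.4]. If 𝒜 is increasing, then (d/dr) μ_r(𝒜) = I_r(𝒜).
- **Friedgut's junta theorem** ([Fr]; see [OD, §10.3] for biased measures). For all θ, κ, b > 0 there is an integer c ≥ 1, independent of R, with the following property. If r ∈ [θ, 1−θ] and I_r(𝒜) ≤ b, then μ_r(𝒜 △ ℱ) ≤ κ for some family ℱ whose membership depends on at most c coordinates.

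The next lemma is a two-family version of the decoding argument of Dinur and Safra [DS] and Khot and Regev [KR].

**Lemma 5.** Let α, β, η > 0 with α+β < 1. There is an integer ℓ ≥ 1, independent of R, with the following property. For each ρ ∈ {α,β} and each increasing family 𝒜 with μ_ρ(𝒜) ≥ η, one can choose a set J_ρ(𝒜) ⊆ [R] of size at most ℓ, in such a way that the following holds.

Let 𝒜, ℬ be increasing with μ_α(𝒜) ≥ η and μ_β(ℬ) ≥ η. Let π, π′ be permutations such that π(S) ∩ π′(S′) ≠ ∅ for all S ∈ 𝒜 and S′ ∈ ℬ. Then π(J_α(𝒜)) ∩ π′(J_β(ℬ)) ≠ ∅.

*Proof.* Put θ = min{α, β, (1−α−β)/2}. Take c from Friedgut's theorem with κ = η/8 and b = 1/θ.

*Defining the lists.* Given ρ and 𝒜, the Margulis–Russo formula and the mean value theorem give r ∈ [ρ, ρ+θ] ⊆ [θ, 1−θ] with I_r(𝒜) ≤ 1/θ. Let ℱ be the family given by Friedgut's theorem. It depends on a set C of at most c coordinates.

Since μ_r(𝒜) ≥ η, we have μ_r(ℱ) ≥ 7η/8, and hence μ_r(𝒜 | ℱ) ≥ 6/7. Define the increasing family

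$$\mathcal A^*=\{S: S\cup C\in\mathcal A\}.$$

Among all ways to fix S∩C, the choice S∩C = C maximizes the conditional probability of 𝒜. Therefore μ_r(𝒜\*) ≥ 6/7. The event C ⊆ S has probability at least θ^c, so I_r(𝒜\*) ≤ θ^{−c} I_r(𝒜) ≤ θ^{−c−1}. Put

$$J_\rho(\mathcal A)=C\cup\{i:\mathrm{Inf}^r_i(\mathcal A^*)\ge\theta^c/(4c)\}.$$

This set has at most ℓ := ⌈c+4cθ^{−2c−1}⌉ elements.

We claim that every set Y with |Y| ≤ c and Y ∩ J_ρ(𝒜) = ∅ satisfies

$$\Pr_{S\sim\mu_r}\big[(S\setminus Y)\cup C\in\mathcal A\big]\ \ge\ \tfrac67-\tfrac14\ >\ \tfrac12. \tag{1}$$

To see this, delete the elements of Y from S one at a time. Suppose Y′ has been deleted and i is next. The set can leave 𝒜\* at this step only if i is pivotal for 𝒜\* at S∖Y′. The law of S∖Y′ is μ_r conditioned on avoiding Y′, an event of probability at least θ^c. So the set leaves at this step with probability at most θ^{−c} Inf_i^r(𝒜\*) ≤ 1/(4c). Summing over the steps proves (1).

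*The lists intersect.* Property (1) is preserved when a family, its set C and its list are permuted together. So we may take π and π′ to be the identity.

Let (r, C) and (r′, C′) be the data chosen for 𝒜 and ℬ, and suppose that the two lists are disjoint. Since r+r′ ≤ α+β+2θ ≤ 1, we can couple S ∼ μ_r and S′ ∼ μ_{r′} so that they are always disjoint. By (1), with positive probability both

$$(S\setminus C')\cup C\in\mathcal A\qquad\text{and}\qquad (S'\setminus C)\cup C'\in\mathcal B .$$

These two sets are disjoint, contrary to the hypothesis. ∎

### Random walks in a unique game

A *random root* is a vertex z ∈ V chosen with probability deg(z)/|E|. A random walk follows a uniformly random incident edge at each step.

For a walk γ, let end(γ) be its last vertex. Let π_γ be the composition of the permutations along γ, where π_e is inverted when e is traversed from V′ to V. Thus π_γ transports labels from the start of γ to its end.

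Let P be the two-step random walk operator on functions on V. We use the inner product given by the law of the random root. Then P = W\*W, where W is the averaging operator from functions on V to functions on V′, and V′ is also weighted by degree. So P is self-adjoint with spectrum in [0,1].

**Lemma 6.** Let z be a random root. Let γ, γ′ be independent random walks of length 2t from z, where t ≥ 1.

(a) If a labelling violates at most a ζ fraction of the edges, then γ contains a violated edge with probability at most 2tζ.

(b) Assign to each v ∈ V a set Λ(v) ⊆ [R] of size at most ℓ, and write Λ_γ = π_γ^{−1}(Λ(end(γ))). Then Pr[Λ_γ ∩ Λ_{γ′} ≠ ∅] ≤ ℓ² val(𝒰).

(c) If Z ⊆ V and h = P^{t′}1_Z for an integer t′ ≥ 1, then 𝔼|h(z) − h(end(γ))| ≤ √(t/t′).

*Proof.* (a) Each edge of γ is uniformly distributed in E.

(b) Construct a random labelling as follows. Independently, each vertex of V runs a random walk of length 2t, and each vertex of V′ runs one of length 2t−1. All these walks end in V. Each vertex pulls back the list at the end of its walk and takes a uniformly random element as its label. If the list is empty, it takes any label.

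Now take a uniformly random edge e = zz′. Given z, the walk of z and the walk "e followed by the walk of z′" are independent random walks of length 2t from z. If their pulled-back lists intersect, then e is satisfied with probability at least ℓ^{−2}. The expected satisfied fraction is at most val(𝒰), which gives the claim.

(c) For ξ ∈ [0,1] we have ξ^{2t′}(1−ξ^t) ≤ tξ^{2t′}(1−ξ) ≤ t/(2t′+1). Since ‖1_Z‖ ≤ 1,

$$\mathbb E\big(h(z)-h(\mathrm{end}(\gamma))\big)^2=2\big\langle 1_Z,\,(P^{2t'}-P^{2t'+t})1_Z\big\rangle\le t/t' .$$

Now apply Cauchy–Schwarz. ∎

## 4. Proof of Theorem 4

### 4.1 Parameters

Put η = ε/9, and take ℓ from Lemma 5 for α, β, η. Then define, in this order,

$$K=\lceil 1/\eta\rceil,\qquad D=\lceil\max\{\ell/\eta,\ \eta^{-2}\}\rceil,\qquad q=\lceil 2KD/\eta\rceil^2,\qquad t_s=q^s\quad(1\le s\le K),$$

$$\delta=\frac{\eta}{D^2\ell^2},\qquad \zeta=\frac{\eta}{4KD\,t_K}.$$

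None of these numbers depends on R or on the game.

### 4.2 Construction

**Stars and sites.** A *star* consists of a root z ∈ V and, for each s ∈ [K], a sequence of D walks of length 2t_s from z. We call these the *s-walks* of the star. A *random star* has a random root and independent random walks. (Stars of single edges are used in [KR].)

Let Q = |E|^{1+2D(t_1+…+t_K)}, which is polynomial in |E|. Every star σ has probability Pr(σ) ≥ 1/Q. Make ⌈Q·Pr(σ)⌉ copies of σ, and call the copies *sites*. Each multiplicity lies between Q·Pr(σ) and 2Q·Pr(σ), so there are between Q and 2Q sites. Hence every nonnegative function φ on stars satisfies

$$\text{average of }\varphi\text{ over sites}\ \le\ 2\,\mathbb E\,\varphi(\text{random star}). \tag{2}$$

We write z_σ for the root of the site σ.

**Agents.** For every site σ and every x ∈ Ω^R, create a copy of the gadget. Its agents are written (σ,x,a), where a is a gadget agent. Let N be the total number of men. Every site has the same number of men, and equally many women. Define

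$$S(x,a)=\{i\in[R]: a\text{ is unmatched in }M_{x_i}\}.$$

For uniform x, this set has law μ_{p_a}.

**Edges.** The edges of the gadget copies have *level* 0.

A man (σ,x,m) and a woman (σ′,y,w) are *s-linked* if there are an s-walk γ of σ and an s-walk γ′ of σ′ such that

$$\mathrm{end}(\gamma)=\mathrm{end}(\gamma')\qquad\text{and}\qquad\pi_\gamma(S(x,m))\cap\pi_{\gamma'}(S(y,w))=\varnothing. \tag{3}$$

Every linked pair that is not already an edge of level 0 becomes an edge. Its level is the least s for which the pair is s-linked.

**Preferences.** Each agent first ranks its level-0 neighbours as in the gadget. It then ranks all its other neighbours strictly, by increasing level and arbitrarily within a level.

For fixed R the construction takes polynomial time. Part 1 of the theorem holds by definition. The number pN is an integer, because it is the number of unmatched men when every copy (σ,x) uses the matching M_{x_1}.

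### 4.3 Completeness

Let λ be a labelling that violates at most a ζ fraction of the edges. Call a site *bad* if one of its walks contains a violated edge. By Lemma 6(a) and (2), the fraction of bad sites is at most 2·KD·2t_K·ζ = η.

In the gadget copy (σ,x), use the matching M_{x_i} with i = λ(z_σ). Let M⁰ be the union of these matchings, and call an agent *exposed* if M⁰ does not match it. Thus (σ,x,a) is exposed exactly when λ(z_σ) ∈ S(x,a). Exactly pN men are exposed.

The gadget matchings are maximal, so no level-0 edge joins two exposed agents. The subinstance induced on the exposed agents therefore has strict preferences. Let M¹ be a stable matching of this subinstance [GS], and put M = M⁰ ∪ M¹.

The matching M is stable:

- A level-0 edge has an end that is matched by M⁰ and does not strictly prefer that edge. This end has the same partner in M.
- An edge of positive level cannot block if one of its ends is matched by M⁰.
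- An edge between two exposed agents cannot block, by the choice of M¹.

Suppose two exposed agents, neither at a bad site, are linked through walks ending at v. Then both transported sets in (3) contain λ(v), which is impossible. So every edge of M¹ has an end at a bad site. Bad sites contain at most 2ηN agents, and hence |M¹| ≤ 2ηN. This gives (p−2η)N ≤ def(M) ≤ pN, which proves part 2.

### 4.4 Soundness

Suppose val(𝒰) ≤ δ, and let M be any stable matching of I. Let e_s be the number of its edges of level s.

**Lemma 7.** For every s ∈ [K], we have def(M) ≤ e_s + 8ηN.

Since e_1+…+e_K ≤ N, the lemma gives def(M) ≤ N/K + 8ηN ≤ εN. This is part 3, so it remains only to prove the lemma.

*Proof of Lemma 7.* Fix s. The *level of an agent* is the level of its edge in M, or ∞ if it is unmatched.

We will construct a weight function f on sites with three properties. It equals 1 at most unmatched women, it is small at most men of level greater than s, and it changes little along edges of level less than s.

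**Step 1: lists.** Call a site *man-heavy* if at least an η fraction of its men have level greater than s. Call it *woman-heavy* if at least an η fraction of its women are unmatched.

If σ is man-heavy, choose a gadget man m such that (σ,x,m) has level greater than s for at least an η fraction of all x. Let 𝒜_σ be the increasing family generated by the sets S(x,m) for those x. Then μ_α(𝒜_σ) ≥ μ_{p_m}(𝒜_σ) ≥ η.

If σ is woman-heavy, define ℬ_σ in the same way from its unmatched women. Then μ_β(ℬ_σ) ≥ η.

Let Z ⊆ V be the set of ends of the s-walks of woman-heavy sites. For each v ∈ Z, fix a woman-heavy site σ′ and an s-walk γ′ of σ′ that ends at v, and put

$$\Lambda(v)=\pi_{\gamma'}\big(J_\beta(\mathcal B_{\sigma'})\big).$$

For v ∉ Z put Λ(v) = ∅. With the notation of Lemma 6(b), we claim:

$$\text{if }\sigma\text{ is man-heavy and its }s\text{-walk }\gamma\text{ ends in }Z,\text{ then }\ \Lambda_\gamma\cap J_\alpha(\mathcal A_\sigma)\ne\varnothing. \tag{4}$$

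Indeed, let σ′ and γ′ be the site and walk fixed for end(γ). Suppose π_γ(S) ∩ π_{γ′}(S′) = ∅ for some S ∈ 𝒜_σ and S′ ∈ ℬ_{σ′}. The same then holds for generating sets contained in S and S′. So a man of level greater than s is s-linked to an unmatched woman. They are joined by an edge of level at most s, and this edge blocks M. Hence no such S and S′ exist, and Lemma 5 gives (4).

**Step 2: weights.** Let f(σ) ∈ [0,1] be the fraction of the D s-walks of σ that end in Z. Give every agent at σ the weight f(σ).

At a woman-heavy site, f = 1 by the definition of Z. The other sites contain at most ηN unmatched women. Therefore

$$\text{weight of the unmatched women}\ \ge\ \mathrm{def}(M)-\eta N. \tag{5}$$

Say that a site has a *collision* if the D sets Λ_γ, one for each of its s-walks, are not pairwise disjoint. Lemma 6(b) holds for every list assignment, and in particular for Λ. Together with (2), it shows that the fraction of sites with a collision is at most

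$$2\binom D2\ell^2\delta\le\eta .$$

Let σ be man-heavy with no collision. At most ℓ of its pairwise disjoint sets Λ_γ can meet J_α(𝒜_σ). By (4), f(σ) ≤ ℓ/D ≤ η.

Now split the men of level greater than s into three groups: those at sites that are not man-heavy, those at man-heavy sites with a collision, and the rest. Each group has weight at most ηN. Hence

$$\text{weight of the men of level greater than }s\ \le\ 3\eta N. \tag{6}$$

**Step 3: edges of lower level.** Put h = P^{t_s}1_Z and define

$$\Delta(\sigma)=|f(\sigma)-h(z_\sigma)|+\sum_{1\le j<s}\ \sum_{\gamma\text{ a }j\text{-walk of }\sigma}|h(z_\sigma)-h(\mathrm{end}(\gamma))| .$$

For a random star with root z, the value f is an average of D independent indicators, each of mean h(z). So the first term has expectation at most 1/(2√D). By Lemma 6(c), each of the at most KD other terms has expectation at most 1/√q. By (2), the average of Δ over sites is at most

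$$\frac1{\sqrt D}+\frac{2KD}{\sqrt q}\le2\eta .$$

Consider an edge of level j < s between agents at sites σ and σ′. If j = 0, then σ = σ′. Otherwise σ and σ′ have j-walks with a common end v. Then |f(σ)−h(v)| ≤ Δ(σ) and |f(σ′)−h(v)| ≤ Δ(σ′). In both cases,

$$|f(\sigma)-f(\sigma')|\le\Delta(\sigma)+\Delta(\sigma').$$

Sum this over the edges of M of level less than s. Each of the 2N agents lies on at most one such edge, so

$$\big(\text{weight of the men of level}<s\big)-\big(\text{weight of the women of level}<s\big)\ \le\ 4\eta N. \tag{7}$$

**Step 4: counting.** Every site has as many men as women. So the total weight of the men equals the total weight of the women. The men of level exactly s have weight at most e_s. By (5) and (6),

$$\mathrm{def}(M)-\eta N+\big(\text{weight of the women of level}<s\big)\ \le\ \big(\text{weight of the men of level}<s\big)+e_s+3\eta N .$$

Now (7) gives def(M) ≤ e_s + 8ηN. ∎

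This completes the proofs of Theorems 4 and 1.

## 5. Partial orders on one side: proof of Theorem 2

A *Label Cover* instance consists of a biregular bipartite multigraph (V, V′, E), alphabets Σ for V and Σ′ for V′, and a map π_e: Σ → Σ′ for each edge. Its value is defined as for unique games. For every δ > 0 there are fixed alphabets for which it is NP-hard to distinguish value 1 from value at most δ ([ALMSS, Raz]; see [Fe] for the biregular form).

Fix η ∈ (0,1/2) and put δ = η³/(8 ln(1/η)). By adding unused labels, assume that R := |Σ′| ≥ 1/η. Put t = ⌊ηR⌋, so that ηR/2 ≤ t ≤ ηR.

Let X = V′ × Σ′. For v ∈ V and i ∈ Σ, define

$$\Gamma(v,i)=\{(v',\pi_e(i)) : e=vv'\in E\}\subseteq X .$$

A tuple in X^t *conflicts* with (v,i) if one of its entries lies in Γ(v,i).

**Construction.** Let n = |V|·|X|^t, which is polynomial in the input size. There are four kinds of agents.

- There are n *main women*: |X|^t copies of each v ∈ V. Fix a linear order on them.
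- For each main woman w and each i ∈ Σ there is a *label man* a_{w,i}, adjacent only to w.
- There are n *test men*: |V| copies of each tuple in X^t.
- Each test man has a *private woman*, adjacent only to him.

A test man lists all main women in the fixed order, followed by his private woman.

Let w be a copy of v. She prefers a test man to a_{w,i} exactly when his tuple conflicts with (v,i). She makes no other comparisons. This relation is a partial order with no three-element chain.

**Value 1.** Let λ satisfy all edges. Every set Γ(v,λ(v)) is contained in {(v′,λ(v′)) : v′ ∈ V′}, which is a 1/R fraction of X. Let C be the set of test men who conflict with some (v,λ(v)). Then |C| ≤ (t/R)n ≤ ηn.

Match C to the first |C| main women. Match every other main woman w, a copy of v, to a_{w,λ(v)}. Match every other test man to his private woman. This matching has size 2n−|C| ≥ (2−η)n, and it is stable:

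- A main woman matched to a test man prefers nobody to him.
- Any other main woman prefers only men of C to her partner, and these men have earlier women.
- The only neighbour of an unmatched private woman is matched to a main woman, whom he prefers.

**Value at most δ.** We first prove the following claim. If F ⊆ V has size at least η|V| and λ: F → Σ is arbitrary, then at most an η fraction of the tuples conflict with none of the pairs (v,λ(v)), v ∈ F.

Let Y be the union of the sets Γ(v,λ(v)) over v ∈ F. Put k = |Y|/|V′| and Y_{v′} = {i : (v′,i) ∈ Y}. At most an η/2 fraction of the vertices v′ have |Y_{v′}| > 2k/η. By biregularity, at least an η/2 fraction of all edges go from F to a vertex with |Y_{v′}| ≤ 2k/η.

Give each v′ with nonempty Y_{v′} a uniformly random label from Y_{v′}. Each of these edges is then satisfied with probability at least η/(2k). Hence δ ≥ η²/(4k). The fraction of tuples that avoid Y is therefore

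$$(1-k/R)^t\le e^{-\eta k/2}\le e^{-\eta^3/(8\delta)}=\eta .$$

This proves the claim.

Let M be a stable matching, and let B be the set of test men matched to their private women. Then |M| ≤ n+|B|.

Suppose |B| > ηn. Every main woman is matched, since otherwise she would block with a man of B. At most n−|B| main women are matched to test men, so more than ηn are matched to label men. These women are copies of at least η|V| distinct vertices. For each such vertex v, choose one of these copies w, and let a_{w,λ(v)} be her partner.

No man of B conflicts with any (v,λ(v)), since he would block with the chosen copy of v. The claim now gives |B| ≤ ηn, a contradiction. Hence |M| ≤ (1+η)n.

The ratio (2−η)/(1+η) tends to 2 as η → 0. ∎

## 6. Remarks

Theorem 4 also applies to the *smallest* stable matching. With the two-sided gadget and L → ∞, it shows that approximating the minimum size within 2−ε is UG-hard, so the trivial ratio is optimal there too.

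Two questions remain outside our results. We do not determine the threshold when the two sides have different bounds on tie length, both at least 2. Also, Lemma 7 depends on agents preferring shorter scales, so it does not remove the stronger hypotheses from the result of [DMM] on minimum maximal matching in bipartite graphs.
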